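# The Shafarevich conjecture for hypersurfaces in tori: a short proof for every Newton polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ji proved the Shafarevich conjecture for primitive nondegenerate hypersurfaces in a torus, assuming that the Newton polytope has big monodromy and satisfies numerical conditions. We give a short proof that needs none of these hypotheses. It follows the $p$-adic strategy of Lawrence and Venkatesh, but replaces the monodromy computation and the Ax–Schanuel theorem by the nonvanishing of a Wronskian.

## 1. Introduction

Let $\Delta\subset\mathbb R^n$ be a lattice polytope, and write $\theta_i=x_i\,\partial/\partial x_i$. For a Laurent polynomial $f$ with exponents in $\Delta$ and a face $\tau$ of $\Delta$, let $f_\tau$ be the sum of the terms with exponents in $\tau$. Over a field $k$, we call $f$ *$\Delta$-nondegenerate* if $f_\tau,\theta_1f_\tau,\dots,\theta_nf_\tau$ have no common zero in $(\bar k^\times)^n$ for any face $\tau$, including $\Delta$ and its vertices.

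Let $K\subset\overline{\mathbb Q}\subset\mathbb C$ be a number field and $S$ a finite set of its primes. A hypersurface $\{f=0\}\subset\mathbb G_{m,K}^n$ with Newton polytope $\Delta$ has *good reduction* at $\mathfrak p$ if some $\lambda f(tx)$, with $\lambda\in K_{\mathfrak p}^\times$ and $t\in(K_{\mathfrak p}^\times)^n$, has integral coefficients and $\Delta$-nondegenerate reduction.

**Theorem 1.** *For every $\Delta$, $K$ and $S$, there are, up to translation by $(K^\times)^n$, only finitely many hypersurfaces in $\mathbb G_{m,K}^n$ with Newton polytope $\Delta$ and good reduction outside $S$.*

**Previous results.** Ji [Ji, Theorem 10.2] proved this for primitive hypersurfaces, assuming that $\Delta$ has big convolution monodromy and satisfies two inequalities on adjoint Hodge numbers. (Good reduction there means being an $\mathcal O_S$-point of the scheme of smooth nondegenerate hypersurfaces, which implies our condition.) He verified the hypotheses for certain truncated boxes with $n\ge 500000$. To my knowledge, his is the only previous proof of that theorem.

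Chiu [Ch] had obtained a subpolynomial bound for reflexive $\Delta$ and fixed principal determinant. Ji's method comes from Lawrence–Venkatesh [LV] and from the work of Lawrence–Sawin [LS] on abelian varieties. Krämer and Maculan [KM] extended the latter work, still using big monodromy and a numerical inequality.

**What is new.** Theorem 1 contains Ji's theorem and removes all three of its extra hypotheses. Ji's proof uses Tannakian categories of perverse sheaves, generic vanishing, Hodge–Deligne systems, and the non-density theorem of [LS]. That theorem rests in turn on the Ax–Schanuel theorem [BT] and an analysis of semisimplification in reductive groups. We use none of these. Two arguments replace them:

* We study one irreducible *quotient* of the Galois representation instead of its semisimplification. No inequality between Hodge numbers is then needed.
* The required independence of periods is then *linear*. It follows from the irreducibility of an explicit differential module, which we prove directly in §3.

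**Outline.** Given infinitely many hypersurfaces, we may assume that the cohomology groups of suitable Kummer covers have a common quotient $Q$. If $Q$ has a small Hodge weight at a character $\beta$, the periods of an explicit form $\omega_\beta$ satisfy a linear relation along a formal arc. A Wronskian, which is a nonzero polynomial in $\beta$ of bounded degree, excludes this for most $\beta$. So the weights of $Q$ are large at both $\beta$ and $-\beta$, contradicting purity.

**Borrowed ideas.** The use of $p$-adic periods and purity is from [LV]. Twisting by torsion characters with long Frobenius orbits is from [LS]. The idea of Lemma 6(i) appears in [Ji, §7]. The module in §3 is the twisted de Rham module of Dwork theory, as in [Ad, Ba], viewed as an algebraic Mellin transform in the sense of [LoSa].

## 2. Preliminaries

### Standard facts

Besides textbook material, we use the following.

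**(F1)** [Ho] For a field $L$ and a rational polyhedral cone $\sigma$, the ring $L[\sigma\cap\mathbb Z^d]$ is Cohen–Macaulay.

**(F2)** [D1, 3.1.11] Let $Y$ be smooth projective of dimension $d$ in characteristic $0$, and let $\bigcup D_i$ be a normal crossings divisor with each $D_i$ smooth. A $d$-form on $Y\smallsetminus\bigcup D_i$ with pole order at most $k\geq1$ along $D_1$, and at most $1$ along the other $D_i$, has de Rham class in $\mathrm{Fil}^{d+1-k}$.

**(F3)** [D2; Fa1; LV, Lemma 2.3] Fix $n$ and $p$. As $X$ ranges over smooth projective $\mathcal O_S$-schemes with bounded $n$-th Betti number, the $G_K$-representations $H^n_{\text{ét}}(X_{\bar K},\mathbb Q_p)$ are pure of weight $n$ and have finitely many semisimplifications.

**(F4)** [Fa2; BO; LV, §3] Let $X$ be smooth projective over the integers of a finite unramified extension of $\mathbb Q_p$. Then $H^n_{\text{ét}}$ is crystalline, and its $D_{\rm cris}$ is functorially $H^n_{\rm dR}$ with the Hodge filtration and the crystalline Frobenius $\varphi$. In a smooth projective family over a smooth $\mathbb Z_p$-scheme, Gauss–Manin transport between sufficiently close $\mathbb Z_p$-points commutes with $\varphi$.

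**(F5)** [Se, Ch. II–III; BLGGT, Appendix A.2] Let $K'$ be a number field, and let $\psi:G_{K'}\to\overline{\mathbb Q}_p^\times$ be crystalline above $p$ and pure of weight $w$. For $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, let $h_\iota$ be the Hodge–Tate weight (filtration jump) of $\psi$ at $\iota|_{K'}$. Let $\bar\iota$ be $\iota$ precomposed with complex conjugation. Then $h_\iota+h_{\bar\iota}=w$.

### A homogeneous form of the theorem

Let $A\subset\mathbb Z^d$ be a finite set on which a linear form $\deg:\mathbb Z^d\to\mathbb Z$ equals $1$, and put $\sigma=\mathbb R_{\ge0}A$. Call $F=\sum_{a\in A}c_ax^a$ *nondegenerate* if, for every nonzero face $\tau$ of $\sigma$, the polynomials $\theta_1F_\tau,\dots,\theta_dF_\tau$ have no common zero in the torus.

Equivalently, the $\theta_iF$ have no common zero on $\operatorname{Proj}k[\sigma\cap\mathbb Z^d]$. So the nondegenerate $F$ form an open subscheme $U\subset\mathbb A^A_{\mathbb Z}$. The condition says that the vectors $\sum_{a\in A\cap\tau}c_ax^a\,a$ never vanish. It therefore passes to faces, and it survives replacing $\mathbb Z^d$ by the sublattice $\mathbb ZA$.

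A *relation* is an $m\in\mathbb Z^A$ with $\sum m_aa=0$. It gives a translation invariant $c^m=\prod c_a^{m_a}$.

**Theorem 2.** *For every relation $m$, the invariant $c^m$ takes finitely many values on the set of $F\in U(\mathcal O_S)$ with all $c_a\neq0$.*

*Proof that Theorem 2 implies Theorem 1.* Enlarge $S$ so that $\mathcal O_S$ is principal. Put $d=n+1$ and $F=x_df$. Then $f$ is $\Delta$-nondegenerate exactly when $F$ is nondegenerate. We may fix the support $A$ of $F$, as there are finitely many choices.

Good reduction gives $t_{\mathfrak p}\in(K_{\mathfrak p}^\times)^d$ with $F(t_{\mathfrak p}x)\in U(\mathcal O_{\mathfrak p})$. Since $F\in U(K)$, we can take almost all $t_{\mathfrak p}=1$. Translating by an element of $(K^\times)^d$ with the same valuations outside $S$, we get $F\in U(\mathcal O_S)$.

The relations form a finitely generated group, so by Theorem 2 we may fix all the invariants. If $F$ and $F'$ have the same invariants, then $a\mapsto c'_a/c_a$ extends to a homomorphism $\mathbb ZA\to K^\times$. Its values lie in $\mathcal O_S^\times$, because the vertex coefficients are units and the vertices generate a subgroup of finite index. Finally, the homomorphisms that extend to $\mathbb Z^d\to\mathcal O_S^\times$ are translations, and they have finite index in $\operatorname{Hom}(\mathbb ZA,\mathcal O_S^\times)$ because $\mathcal O_S^\times$ is finitely generated. ∎

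## 3. An irreducible differential module

In §§3–4 we assume $\mathbb ZA=\mathbb Z^d$ and $d\ge2$. A *facet form* is a primitive integral linear form $\rho$ that is nonnegative on $\sigma$ and vanishes on a facet.

### The module

Let $(L,\partial)$ be a differential field of characteristic $0$ with constants $C$, and let $F\in U(L)$. Put
$$R=L[\mathbb Z^d],\qquad B=L[\sigma\cap\mathbb Z^d],$$
both graded by $\deg$, with $\partial$ acting on coefficients. The operators
$$s_i=\theta_i+(\theta_iF),\qquad \nabla=\partial+(\partial F)$$
on $R$ commute, being formally the conjugates of $\theta_i$ and $\partial$ by $e^F$. They make $R$ a module with connection over the polynomial ring $P=L[s_1,\dots,s_d]$, where $\partial s_i=0$. Each $x^uB$ is a submodule. Multiplication by $x^u$ commutes with $\nabla$ and satisfies $x^uq(s)=q(s-u)x^u$. For a linear form $\lambda:\mathbb Z^d\to L$, write $\theta_\lambda=\sum\lambda_i\theta_i$ and $s_\lambda=\sum\lambda_is_i$.

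By nondegeneracy, $\theta F=(\theta_1F,\dots,\theta_dF)$ is a homogeneous system of parameters for $B$. By (F1), $B$ has a homogeneous basis over the polynomial ring $L[\theta F]$. Its size $N$ is determined by the Hilbert function of $B$, so it depends only on $\sigma$. Top-degree parts satisfy
$$(q(s)h)_{\rm top}=q_{\rm top}(\theta F)\,h_{\rm top}\qquad(q\in P,\ h\in R).\tag{1}$$
Hence $R$ is torsion-free over $P$. By induction on degree, the same basis is a $P$-basis of $B$, and an element of degree at most $j$ has coordinates of degree at most $j$.

For a facet form $\rho$ we have
$$(s_\rho-\rho(v))\,x^v=\sum_{a\in A}\rho(a)c_ax^{v+a}.\tag{2}$$
Every nonzero term on the right has a larger value of $\rho$ than $x^v$, and no smaller value of any facet form. Iterating gives:

> **(3)** The monomial $x^v$ is carried into $x^uB$ by a product of factors $s_\rho-j$, where $\rho$ is a facet form and $j$ is an integer with $\rho(v)\le j<\rho(u)$.

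In particular, $M=L(s)\otimes_PR=L(s)\otimes_PB$ is a differential module of dimension $N$ over the field $L(s)$, whose constants are $C(s)$. The monomials act semilinearly and bijectively on $M$.

For the rest of §3, assume that $C$ is algebraically closed, that all $c_a\ne0$, and that the following holds.

> **(H)** The function $a\mapsto\partial c_a/c_a$ agrees with a linear form on $A\cap\tau$ for each facet $\tau$, but it agrees with no linear form on all of $A$.

In words, modulo translation, $F$ moves but its facets do not.

**Theorem 3.** *The differential module $M$ is simple, with endomorphism ring $C(s)$.*

Hypothesis (H) enters through the next lemma.

**Lemma 4.** *Let $\rho$ be a facet form, and let $\lambda$ be a linear form agreeing with $\partial c_a/c_a$ on its facet. Put $\partial'=\partial-\theta_\lambda$ and $G=\partial'F$. Then $\theta_\rho F$ divides no power of $G$ in $R$.*

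*Proof.* Newton polytopes add under multiplication. So if $h\mid h'$ and the support of $h'$ lies in that of $h$, then $h'/h\in L$.

Suppose $\theta_\rho F$ divides a power of $G$. Let $h$ be an irreducible factor of $\theta_\rho F$, of multiplicity $\mu$. Then $h\mid G$, and we claim that $h^\mu\mid G$. We may assume $G\neq0$.

If $h\nmid\theta_\rho h$, then $\theta_\rho$ lowers the order of $G$ along $h$ by exactly one. Since $\theta_\rho G=\partial'\theta_\rho F$ is divisible by $h^{\mu-1}$, the claim follows.

If $h\mid\theta_\rho h$, then $\theta_\rho h\in Lh$, so $h$ is homogeneous for the grading by $\rho$. Thus $h^\mu$ divides the top $\rho$-homogeneous part of $\theta_\rho F$, which is a nonzero scalar multiple of a face polynomial $F_\tau$. Nondegeneracy makes $F_\tau$ squarefree, so $\mu=1$.

Hence $\theta_\rho F\mid G$. By the choice of $\lambda$, the support of $G$ lies in that of $\theta_\rho F$, so $G=\gamma\,\theta_\rho F$ with $\gamma\in L$. Then $\partial c_a/c_a=\lambda(a)+\gamma\rho(a)$ on $A$, contrary to (H). ∎

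### Proof of Theorem 3

**Step 1. If $e\ge1$, a nonzero $L(s)$-subspace $M'\subset M$ stable under all $x^{eu}$, $u\in\mathbb Z^d$, equals $M$.**

Since $\mathbb ZA=\mathbb Z^d$, no nontrivial element of $\mu_e^d$ fixes $F$. By Galois theory, $F$ and the $x^{eu}$ generate the field $L(x)$ over $L$. This field has degree $N$ over $L(\theta F)$, which contains $F=\theta_{\deg}F$. So it has a basis $x^{eu_1},\dots,x^{eu_N}$ over $L(\theta F)$. For $0\ne h\in M'\cap R$, the elements $x^{eu_i}h$ are $P$-linearly independent by (1). Thus $M'=M$.

**Step 2. $M$ is semisimple, and $E=\operatorname{End}(M,\nabla)$ is central simple over $C(s)$.**

The sum of the simple submodules is stable under monomials, so it is $M$. Thus $E$ is a finite-dimensional semisimple $C(s)$-algebra.

The normalization of $\mathbb A^d_C$ in the centre of $E$ is a finite cover. Conjugation by monomials shows that its branch locus is invariant under translation by $\mathbb Z^d$. A proper closed subset with this property is empty. Since $\mathbb A^d_C$ is simply connected, the centre is a product of copies of $C(s)$. Its finitely many idempotents are permuted by the monomials, so for some $e\geq1$ they commute with all $x^{eu}$. By Step 1 they are $0$ and $1$.

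**Step 3. If $\varepsilon\in E$ preserves $B$, it preserves $x^uB$ for every $u\in\sigma\cap\mathbb Z^d$.**

The module $x^uB$ is free over $P$, so we may check this after localizing at each height-one prime $(\pi)$. By (3), $x^uB$ and $B$ have the same localization unless $\pi=s_\rho-k$ with $0\le k<\rho(u)$. Fix such a $\pi$, and put
$$\Lambda=B_{(\pi)}\supset\Lambda'=(x^uB)_{(\pi)}.$$
By (3), $(x^vB)_{(\pi)}$ equals $\Lambda$ if $\rho(v)\le k$, and equals $\Lambda'$ if $\rho(v)>k$. So $\Lambda/\Lambda'$ is generated by the $x^v$ with $\rho(v)=k$, and (2) gives $\pi\Lambda\subset\Lambda'$.

Choose a $C(s)$-basis $(\alpha_i)$ of $E$. Central simplicity gives $E\otimes E^{\rm op}\cong\operatorname{End}_{C(s)}(E)$. Hence there are $\gamma_{ijl}\in C(s)$ such that the coordinates of any $\eta=\sum\eta_i\alpha_i\in E$ are
$$\eta_i=\sum_{j,l}\gamma_{ijl}\,\alpha_j\,\eta\,\alpha_l.\tag{4}$$
The $\gamma_{ijl}$, and the matrices of the $\alpha_j$ in a basis of $B$, have poles along only finitely many hyperplanes $s_\rho=\text{const}$. Conjugating the basis by $x^v$ with $\rho(v)\gg0$, we may therefore assume that $\gamma_{ijl}\in P_{(\pi)}$ and $\alpha_j\Lambda'\subset\Lambda'$.

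Suppose $\varepsilon\Lambda'\not\subset\Lambda'$. Then some coordinate $\varepsilon_i$ has a pole along $\pi$. Since $\varepsilon\Lambda\subset\Lambda$, (4) gives
$$\pi^{-1}\Lambda'\subset\varepsilon_i\Lambda'\subset\sum_j\alpha_j\Lambda .$$
So the maps $\pi\alpha_j:\Lambda/\Lambda'\to\Lambda'/\pi\Lambda'$ are jointly surjective.

With the notation of Lemma 4, put $\nabla'=\nabla-s_\lambda=\partial'+G$. It commutes with the $s_i$ and with $E$. Call an element of either quotient *finite* if its iterates under $\nabla'$ span a finite-dimensional $L$-space. The finite elements form a $P$-submodule, and the maps $\pi\alpha_j$ preserve finiteness. The generators $x^v$ of $\Lambda/\Lambda'$ are finite, because
$$\nabla'x^v=(G-\lambda(v))x^v\equiv-\lambda(v)x^v\pmod{\Lambda'}.$$
Hence $q(s)x^u$ is finite in $\Lambda'/\pi\Lambda'$ for some $q\in P\smallsetminus(\pi)$. Reducing $q$ modulo $\pi$, we may assume $s_\rho\nmid q_{\rm top}$.

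So there is a monic operator $T\in L[\nabla']$, of order $e$ say, with
$$T\,q(s)x^u\in\pi\Lambda'\cap x^uB=\pi x^uB.$$
Since $G\ne0$ by Lemma 4, taking top-degree parts gives $G^e\,q_{\rm top}(\theta F)\in(\theta_\rho F)B$. As $B$ is free over $L[\theta F]$, it follows that $G^e\in(\theta_\rho F)B$. This contradicts Lemma 4.

**Step 4. $E=C(s)$.**

Let $E_0\subset E$ be the subring preserving $B$. For $\varepsilon\in E$, the nonzero ideal $\{q\in P:q\varepsilon B\subset B\}$ is principal and stable under $\partial$. A generator with one coefficient equal to $1$ therefore lies in $C[s]$. So $E=C(s)E_0$.

By Step 3, for each $u\in\sigma\cap\mathbb Z^d$ the ring $E_0$ acts on the $L$-line
$$x^uB\Big/\sum_{0\ne v\in\sigma\cap\mathbb Z^d}x^{u+v}B.$$
This gives a ring homomorphism $E_0\to L$ sending $q\in C[s]$ to $q(u)$.

If the simple ring $E$ were noncommutative, its commutators would generate the unit ideal. Clearing denominators, the commutator ideal of $E_0$ would contain a nonzero $q\in C[s]$. Then $q$ would vanish on the Zariski dense set $\sigma\cap\mathbb Z^d$, which is impossible. Thus $E=C(s)$, and the semisimple module $M$ is simple. ∎

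**Corollary 5.** *Let $w_1,\dots,w_r\in L$ be linearly independent over $C$, and put $w=(w_1,\dots,w_r)\in B^r$. There is a nonzero $\delta\in P$ of degree at most $(rN)^2/2$ such that $\delta B^r\subset\sum_jP\,\nabla^jw$.*

*Proof.* If $w$ did not generate the differential module $M^r$, a nonzero morphism $M^r\to M$ would kill it. By Theorem 3 this would give a linear relation among the $w_i$ over $C(s)$, hence over $C$. So $w,\nabla w,\dots,\nabla^{rN-1}w$ is a basis of $M^r$. Let $\delta$ be its determinant in our basis of $B^r$. The coordinates of $\nabla^jw$ have degree at most $j$, which gives the bound. Cramer's rule gives the inclusion. ∎

## 4. Kummer covers

Put $n=d-1$. Let $\Pi$ be the pyramid $\operatorname{conv}(A\cup\{0\})$, and $\Pi^\circ$ its interior. Fix a smooth projective fan $\Sigma$ refining the normal fan of $\Pi$. Call $\beta\in\mathbb R^d$ *nonresonant* if $\nu(\beta)\notin\mathbb Z$ for every primitive ray generator $\nu$ of $\Sigma$. These $\nu$ include the facet forms and $-\deg$.

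Let $\ell$ be a prime and write $x_i=y_i^\ell$, so that $x^\beta$ makes sense for $\beta\in\frac1\ell\mathbb Z^d$. Let $Z_F$ be the hypersurface $F(x)=1$ in the $y$-torus, and let $X_F$ be its closure in the toric variety of $\Sigma$.

On each torus orbit, the equation $1-F$ restricts, up to a monomial, to $1$, $-F_\tau$ or $1-F_\tau$. By nondegeneracy, $X_F$ is therefore smooth and transverse to all orbits, as in [Kh]. We obtain a smooth projective family of $n$-folds over $U[1/\ell]$, with a relative normal crossings boundary and an action of $\mu_\ell^d$.

A subscript $\beta$ denotes the eigenspace on which $\zeta\in\mu_\ell^d$ acts by $\zeta^{\ell\beta}$. It depends only on $\beta$ modulo $\mathbb Z^d$. Put $H_\beta=H^n_{\rm dR}(X_F)_\beta$.

Let $\Omega$ be the contraction of $\frac{dx}x=\bigwedge\frac{dx_i}{x_i}$ with the Euler field $\theta_{\deg}$. Since $\theta_{\deg}F=1$ on $Z_F$, the form $\Omega$ restricts to a nowhere vanishing $n$-form there. Put $\omega_\beta=x^\beta\Omega$.

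**Lemma 6.** *Let $L$ be a differential field of characteristic $0$, let $F\in U(L)$, and let $\beta\in\frac1\ell\mathbb Z^d$ be nonresonant.*

*(i) Restriction $H_\beta\to H^n_{\rm dR}(Z_F)_\beta$ is an isomorphism. We use it to regard $[\omega_\beta]$ as an element of $H_\beta$.*

*(ii) If $\beta\in k\Pi^\circ$ for an integer $k\ge1$, then $[\omega_\beta]\in\mathrm{Fil}^{n+1-k}H_\beta$. If $k=1$, this class is nonzero.*

*(iii) There is an $L$-linear surjection $\kappa_\beta:B\to H_\beta$ that intertwines $\nabla$ with the Gauss–Manin connection and satisfies*
$$\kappa_\beta(1)=[\omega_\beta],\qquad \kappa_\beta(q(s)h)=q(-\beta)\,\kappa_\beta(h).$$
*In particular $\dim H_\beta\le N$.*

*Proof.* (i) By the Lefschetz principle we may work over $\mathbb C$. Each toric stratum of $X_F\smallsetminus Z_F$ is fixed pointwise by $\nu(\mu_\ell)$ for some ray generator $\nu$, and the character $-\beta$ is nontrivial on this subgroup. So the compactly supported cohomology of each stratum has no $(-\beta)$-part. Hence $H^n_c(Z_F)_{-\beta}\cong H^n(X_F)_{-\beta}$, and Poincaré duality gives (i).

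(ii) Put $\eta_k=x^\beta(1-F)^{-k}\frac{dx}x$. Since $\beta\in k\Pi^\circ$, this form has no pole along the toric boundary. By (F2), its class lies in $\mathrm{Fil}^{d+1-k}H^d_{\rm dR}(\mathbb G_m^d\smallsetminus Z_F)$. Its residue therefore lies in $\mathrm{Fil}^{n+1-k}H^n_{\rm dR}(Z_F)$.

The Lie derivative of $\eta_j$ along $\theta_{\deg}$ is exact and equals $(\deg\beta-j)\eta_j+j\eta_{j+1}$. As $\deg\beta\notin\mathbb Z$, the class $[\eta_k]$ is a nonzero multiple of $[\eta_1]$, whose residue is $\pm[\omega_\beta]$. The isomorphism (i) is strict for the Hodge filtration, which proves the first claim. If $k=1$, then $\omega_\beta$ is a nonzero regular $n$-form on $X_F$, so its class is nonzero.

(iii) For any $\alpha\in\frac1\ell\mathbb Z^d$, the following identities hold in $H^n_{\rm dR}(Z_F)$:
$$\deg(\alpha)\,[(\theta_iF)\,\omega_\alpha]=\alpha_i[\omega_\alpha],\qquad\nabla_{\rm GM}[\omega_\alpha]=-\deg(\alpha)\,[(\partial F)\,\omega_\alpha].\tag{5}$$
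For the first, the exterior derivative of the contraction of $\omega_\alpha$ with $\theta_i$ restricts on $Z_F$ to $(\alpha_i-\deg(\alpha)\,\theta_iF)\,\omega_\alpha$. For the second, take the Lie derivative along $\partial-(\partial F)\theta_{\deg}$. This derivation lifts $\partial$ and is tangent to $Z_F$. It kills $\Omega$, which is a wedge of forms $d\log x^v$ with $\deg v=0$.

Define nonzero rationals $\gamma_j$, for $j\in\mathbb Z$, by $\gamma_0=1$ and $\gamma_{j+1}=-(\deg\beta+j)\gamma_j$. Define $\kappa_\beta$ on $R$ by
$$\kappa_\beta(x^v)=\gamma_{\deg v}\,[\omega_{\beta+v}].$$
The required identities follow from (5) with $\alpha=\beta+v$. Since $Z_F$ is affine, $\kappa_\beta(R)=H_\beta$. By (3) and nonresonance, $\kappa_\beta(B)=\kappa_\beta(R)$. ∎

## 5. Proof of Theorem 2

We use induction on $|A|$, and we may assume $\mathbb ZA=\mathbb Z^d$. Suppose that $c^m$ takes distinct values on an infinite sequence $F_1,F_2,\dots$ as in the theorem. Then $|A|>d\ge2$. Applying the induction hypothesis to the facets and passing to a subsequence, we may assume:

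> **(6)** The invariant of every relation supported on a facet is constant along the sequence.

### 5.1. Choosing the characters and the prime

*The interior of $\sigma$ contains a lattice point $u$ with $\deg u\le n$.* Choose $d+1$ elements of $A$ spanning $\mathbb R^d$. They satisfy a nontrivial relation $\sum_{a\in I}e_aa=\sum_{a\in J}e_aa$, with $I,J$ disjoint and all $e_a>0$. The elements are distinct and have degree $1$, so we may assume $|I|\ge2$. Let $u$ be the sum of the chosen elements outside $I$, so that $\deg u\le n$. A facet form vanishing on $u$ would vanish on its summands, hence on $J$, hence on $I$, hence on $\mathbb R^d$. So $u$ is interior.

The open set
$$\Theta=\Pi^\circ\cap(u-n\Pi^\circ)$$
contains all small positive multiples of $u$, so it is nonempty.

Choose $b\in\mathbb R^d$ whose positive multiples are dense modulo $\mathbb Z^d$. Then $b$ is nonresonant, and some finite set of points $jb+v$, with integers $j\ge1$ and $v\in\mathbb Z^d$, lies in $\Theta$ but on no hypersurface of degree at most $N^6$. Both conditions are open in $b$. So we may move $b$ into $\frac1\ell\mathbb Z^d$, where $\ell$ is a large prime that is unramified in $K$ and exceeds these finitely many $j$. Put
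$$\mathcal C=\{jb+v:\ j\in\mathbb Z\smallsetminus\ell\mathbb Z,\ v\in\mathbb Z^d\}.$$
Every element of $\mathcal C$ is nonresonant, and:

> **(7)** No nonzero polynomial of degree at most $N^6$ vanishes on $\mathcal C\cap\Theta$.

Since these points are rational, (7) holds for polynomials over any field of characteristic $0$.

The Galois closure of $K$ is linearly disjoint from $\mathbb Q(\mu_\ell)$. By Chebotarev's theorem, we may choose a large prime $p$, below no prime of $S$, that splits completely in $K$ and is a primitive root modulo $\ell$. Multiplication by $p$ permutes $\mathcal C/\mathbb Z^d$ transitively.

### 5.2. A common quotient

The group $\Gamma=\mu_\ell^d(\overline{\mathbb Q})\rtimes G_K$ acts on $V_j=H^n_{\text{ét}}(X_{F_j,\overline{\mathbb Q}},\mathbb Q_p)$. Consider the direct summand on which $\mu_\ell^d$ acts through the quotient $\zeta\mapsto\zeta^{\ell b}$ and has no invariants. It is nonzero by Lemma 6(ii). Let $Q_j$ be an irreducible $\Gamma$-quotient of it.

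By (F3), the irreducible $G_K$-quotients of the $Q_j$ lie in a finite list. By Frobenius reciprocity, each $Q_j$ embeds in the induction to $\Gamma$ of a member of that list. So, after passing to a subsequence, all $Q_j$ are isomorphic to a single $Q\ne0$, and we have surjections $V_j\to Q$.

An embedding $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ sends $K$ into $\mathbb Q_p$. It gives a filtered $\varphi$-module $D_\iota(Q)=(Q\otimes B_{\rm cris})^{G_{\mathbb Q_p}}$ over $\mathbb Q_p$. The subspace of $Q\otimes B_{\rm cris}$ on which each $\zeta\in\mu_\ell^d$ acts as the scalar $\iota(\zeta^{\ell\beta})\in B_{\rm cris}$ is Galois stable. Hence
$$D_\iota(Q)=\bigoplus_{\beta\in\mathcal C/\mathbb Z^d}D_\iota(Q)_\beta .$$
Frobenius raises $\ell$-th roots of unity to the $p$-th power, so $\varphi$ maps the $\beta$-part isomorphically onto the $p\beta$-part. In particular all these parts are nonzero. By functoriality in (F4), the same construction applied to $V_j$ gives the grading of $H^n_{\rm dR}(X_{F_j})$ used in §4.

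### 5.3. The Hodge weights of $Q$ are large

Put $L=\overline{\mathbb Q}_p((t))$, $\partial=d/dt$ and $C=\overline{\mathbb Q}_p$.

**Proposition 7.** *For each $\iota$ there is a nonzero $\delta_\iota\in L[s]$ of degree at most $N^6/2$ with the following property. If $1\le k\le n$, $\beta\in\mathcal C\cap k\Pi^\circ$ and $\delta_\iota(-\beta)\ne0$, then*
$$\mathrm{Fil}^{n+1-k}D_\iota(Q)_\beta=D_\iota(Q)_\beta .$$

*Proof.* **Periods.** Use $\iota$ to regard the $F_j$ as points of the compact set $U(\mathbb Z_p)$. Passing to a subsequence, assume they lie in a small closed polydisc on which the Gauss–Manin connection is trivial. By (F4), parallel transport identifies all the $H^n_{\rm dR}(X_{F_j}/\mathbb Q_p)$ with one graded $\varphi$-module $D$. The class $[\omega_\beta]$ becomes an analytic function $\varpi_\beta(F)$ on the polydisc, with values in $D_\beta$.

The maps $V_j\to Q$ induce surjections $g_j:D\to D_\iota(Q)$. By Lemma 6(ii), each pair $(F,g)=(F_j,g_j)$ satisfies the following analytic equations.

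> **(8)** The map $g$ is graded and commutes with $\varphi$. Moreover, $g(\varpi_\beta(F))\in\mathrm{Fil}^{n+1-k}D_\iota(Q)_\beta$ for $1\le k\le n$ and $\beta\in\mathcal C\cap k\Pi^\circ$.

**A formal arc.** Rescale the $g_j$ so that their matrices have entries in $\mathbb Z_p$. The points $z_j=(F_j,g_j)$ then lie in a closed polydisc, whose Tate algebra is Noetherian. So some irreducible component of their Zariski closure contains infinitely many $z_j$, say including $z_1$.

Let $h$ be the polynomial obtained from $c^m-c^m(F_1)$ by clearing denominators. It vanishes at $z_1$ and at no other $z_j$. By Krull's intersection theorem, $h$ is not nilpotent in the completed local ring of the component at $z_1$. Divide this ring by a prime maximal among those not containing $h$. The result is a one-dimensional complete local domain, whose normalization is a power series ring in one variable over a finite extension of $\mathbb Q_p$.

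We obtain an arc $(F(t),g(t))$ over $C[[t]]$ through $z_1$. It satisfies the equations (6) and (8), and $c^m$ is nonconstant on it. Since it passes through $z_1$, the polynomial $F(t)$ is nondegenerate with nonzero coefficients, and $g(t)$ is surjective.

A function on a set of lattice vectors extends to a linear form exactly when it respects all their integer relations. Taking logarithmic derivatives of the invariants therefore shows that $F(t)$ satisfies (H). We now apply §3 to $F(t)$.

**The Wronskian.** Let $w_1,\dots,w_r$ be a $C$-basis of the span of the matrix entries of $g(t)$ on $D_b$. By Lemma 6(iii) and surjectivity, $1\le r\le N^2$. Since $g(t)$ commutes with $\varphi$, and $\varphi$ permutes the parts indexed by $\mathcal C/\mathbb Z^d$ transitively, the entries of $g(t)$ on *every* $D_\beta$ with $\beta\in\mathcal C$ lie in this same span. Let $\delta_\iota$ be the polynomial that Corollary 5 attaches to $w=(w_1,\dots,w_r)$.

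Let $\beta\in\mathcal C\cap k\Pi^\circ$, and suppose that a nonzero linear form $\xi$ on $D_\iota(Q)_\beta$ kills $\mathrm{Fil}^{n+1-k}$. On $D_\beta$, write $\xi\circ g(t)=\sum w_i\xi_i$ with constant linear forms $\xi_i\in D_\beta^\vee\otimes C$. They are not all zero, because $g(t)$ is surjective.

Along the arc, $H_\beta=D_\beta\otimes L$ with connection $1\otimes\partial$. Define
$$\Psi:B^r\to L,\qquad\Psi(h_1,\dots,h_r)=\sum_i\xi_i(\kappa_\beta(h_i)).$$
By Lemma 6(iii), $\Psi$ is nonzero and satisfies $\Psi\circ\nabla=\partial\circ\Psi$ and $\Psi\circ q(s)=q(-\beta)\Psi$. By (8),
$$\Psi(w)=\xi\big(g(t)\,\varpi_\beta(F(t))\big)=0 .$$
So $\Psi$ kills $\sum_jP\,\nabla^jw$, which contains $\delta_\iota B^r$. Hence $\delta_\iota(-\beta)=0$. ∎

### 5.4. The contradiction

Fix an embedding $\iota$, and let $\bar\iota$ be as in (F5). By (7), there is a $\beta\in\mathcal C\cap\Theta$ with
$$\delta_\iota(-\beta)\,\delta_{\bar\iota}(\beta-u)\ne0 .$$
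Apply Proposition 7 at $\iota$ to $\beta\in\mathcal C\cap\Pi^\circ$, and at $\bar\iota$ to $u-\beta\in\mathcal C\cap n\Pi^\circ$. This gives
$$\mathrm{Fil}^nD_\iota(Q)_\beta=D_\iota(Q)_\beta,\qquad\mathrm{Fil}^1D_{\bar\iota}(Q)_{-\beta}=D_{\bar\iota}(Q)_{-\beta}.\tag{9}$$

Let $W\subset Q\otimes\overline{\mathbb Q}_p$ be the eigenspace on which $\zeta\in\mu_\ell^d$ acts by $\iota(\zeta^{\ell\beta})=\bar\iota(\zeta^{-\ell\beta})$. It is a nonzero representation of $G_{K(\mu_\ell)}$, crystalline above $p$ and pure of weight $n$. By the definition of the gradings, its Hodge–Tate weights at $\iota$ and $\bar\iota$ are the filtration jumps of $D_\iota(Q)_\beta$ and $D_{\bar\iota}(Q)_{-\beta}$ respectively.

So (9) shows that the character $\det W$ satisfies
$$h_\iota+h_{\bar\iota}\ge(n+1)\dim W .$$
But $\det W$ is pure of weight $n\dim W$, so this contradicts (F5). This proves Theorem 2, and hence Theorem 1. ∎
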